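\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.1in]{geometry}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\sem}{\setminus}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{The Weyl--Berry Conjecture\\ for SLE and for Self-Similar Drums}
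\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\kappa\in(0,8)$ and $d=1+\frac\kappa8$. We prove that a bounded analytic domain $D$ cut along an SLE$_\kappa$ curve $\gamma$ almost surely has
$\frac{|D|}{4\pi}\lambda-c_\kappa\Cont(\gamma)\lambda^{d/2}+o(\lambda^{d/2})$
Dirichlet eigenvalues below $\lambda$. Here $\Cont$ is the $d$-dimensional Minkowski content, and $c_\kappa>0$ is deterministic. This is the two-term law predicted by Berry and Lapidus, with no averaging in $\lambda$. It recovers the natural parametrization of SLE from the spectrum. We also treat the interior of an SLE loop for $\kappa\le4$. The proof rests on a deterministic criterion in $\R^n$, which also gives the second term conjectured by Lapidus for nonlattice self-similar drums, including connected ones such as snowflakes.
\end{abstract}

\section{Introduction}
\subsection{Overview}
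For $\kappa\in(0,8)$, the Schramm--Loewner evolution SLE$_\kappa$ (\cite{Sch}) is a random curve of dimension $d=1+\frac\kappa8$ (\cite{RS,Bf}). Its natural length was constructed in \cite{LS,LZ}, and Lawler and Rezaei (\cite{LR}) identified it with the $d$-dimensional Minkowski content. Zhan (\cite{Holder}) proved that SLE run at unit speed for this length is locally H\"older continuous of every order below $1/d$, away from the boundary. Holden and Yuan (\cite{HY}) then found the sharp modulus of continuity and variation. Recently the content was identified with an exact Hausdorff measure (\cite{OA,ZH}). These results relate the content to the metric geometry of the curve.

Minkowski content is also the subject of an older problem in analysis. For a bounded open set $\Omega\subset\R^n$, let $N_\Omega(\lambda)$ be the number of eigenvalues of the Dirichlet Laplacian $-\Delta$ that are less than $\lambda$. Weyl's law says that
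$$E_\Omega(\lambda):=N_\Omega(\lambda)-w_n|\Omega|\lambda^{n/2}=o(\lambda^{n/2}),\qquad w_n=(2\pi)^{-n}|B(0,1)|,$$
where $|\cdot|$ is the Lebesgue measure. For smooth domains with few periodic billiard orbits, the next term is given by the surface area (\cite{Iv}). Berry (\cite{Berry}) conjectured in 1979 that a boundary of fractal dimension $d\in(n-1,n)$ contributes a term of order $\lambda^{d/2}$, proportional to its $d$-dimensional size. Brossard and Carmona (\cite{BC}) showed that this fails for Hausdorff dimension, and proposed Minkowski dimension instead. Lapidus (\cite{La1}) proved that $E_\Omega(\lambda)=O(\lambda^{d/2})$ when the upper Minkowski content is finite. He formulated the modified Weyl--Berry conjecture
\begin{equation}E_\Omega(\lambda)\sim-c\,\Cont(\pa\Omega)\,\lambda^{d/2},\qquad \Cont(S):=\lim_{r\downarrow0}r^{d-n}|\{z:\dist(z,S)\le r\}|.\label{WB}\end{equation}

Lapidus and Pomerance proved (\ref{WB}) for $n=1$ (\cite{LP1}), and showed that for $n\ge2$ the existence of the content is not a sufficient hypothesis (\cite{LP2}). The question is then whether the naturally occurring fractals have such a second term. For nonlattice self-similar boundaries this was conjectured in \cite{La2}.

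Second terms for $N_\Omega$ have been obtained for sets assembled from disjoint or almost decoupled pieces, and for other specially designed domains (\cite{FV,LV,MV}; see \cite{CCH} for random examples). For snowflakes, the asymptotics that we know of concern smoothed quantities such as the heat content (\cite{FLV,BH}). For SLE, the closest result is that of Qiao (\cite{Qi}), who relates the small Brownian loops hitting SLE$_2$ to its content. Heat asymptotics do not imply (\ref{WB}), because $E_\Omega$ is not monotone.

In this paper we obtain the second term of $N_\Omega$ itself, both for SLE and for nonlattice self-similar drums.

\subsection{Main results}
Whenever SLE is discussed, $\kappa\in(0,8)$ is fixed, $n=2$ and $d=1+\frac\kappa8$. Chordal curves are parametrized by capacity, and $\gamma([0,\infty])$ is the whole curve with its endpoints.

\begin{Theorem}\label{T-SLE}
There is a constant $c_\kappa\in(0,\infty)$ with the following property. Let $D$ be the interior of an analytic Jordan curve, and let $\gamma$ be a chordal SLE$_\kappa$ curve in $D$. Almost surely, for every $t\in(0,\infty]$,
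\begin{equation}N_{D\sem\gamma([0,t])}(\lambda)=\frac{|D|}{4\pi}\lambda-c_\kappa\Cont(\gamma([0,t]))\,\lambda^{d/2}+o(\lambda^{d/2}),\qquad\lambda\to\infty.\label{main}\end{equation}
If $\kappa\le4$, then almost surely each of the two components $\Omega$ of $D\sem\gamma$ satisfies
\begin{equation}N_\Omega(\lambda)=\frac{|\Omega|}{4\pi}\lambda-\frac{c_\kappa}2\Cont(\gamma)\,\lambda^{d/2}+o(\lambda^{d/2}).\label{side}\end{equation}
\end{Theorem}

In particular, the spectrum of a single sample determines both $\kappa$ and the natural length. As the curve grows, the eigenvalues increase. The next statement says that the natural parametrization counts how many of them have crossed a high level.

\begin{Corollary}
In the setting of Theorem \ref{T-SLE}, almost surely, uniformly in $t$,
$$\Cont(\gamma([0,t]))=\lim_{\lambda\to\infty}\frac{N_D(\lambda)-N_{D\sem\gamma([0,t])}(\lambda)}{c_\kappa\lambda^{d/2}}.$$
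\end{Corollary}
\begin{proof}
Use (\ref{main}) and the classical bound $E_D(\lambda)=O(\sqrt\lambda\log\lambda)$. The convergence is uniform because the functions increase in $t$ and their limit is continuous on $[0,\infty]$.
\end{proof}

\begin{Theorem}\label{T-loop}
Let $\kappa\le4$. For almost every loop $\gamma$ under the unrooted SLE$_\kappa$ loop measure of \cite{loop}, the interior $\Omega$ of $\gamma$ satisfies (\ref{side}).
\end{Theorem}

For $\kappa=8/3$ this measure describes the outer boundary of a Brownian loop (\cite{We,loop}). So the filled Brownian loop obeys (\ref{WB}) with exponent $d/2=2/3$.

We now state the criterion behind these theorems. For an open set $\Omega\subset\R^n$, let
$$\delta(x)=\delta^\Omega(x)=\dist(x,\Omega^c)-\dist(x,\Omega),\qquad \delta_{z,r}(x)=r^{-1}\delta(z+rx).$$
Thus $\Omega=\{\delta>0\}$ and $|\delta|=\dist(\cdot,\pa\Omega)$, and $\delta_{z,r}$ is the picture of $\Omega$ at position $z$ and scale $r$. Let $\LL$ be the space of $1$-Lipschitz functions on $\R^n$ with locally uniform convergence. It is locally compact, since the sets $\{f:|f(0)|\le R\}$ are compact. The \emph{local statistics} of $\Omega$ at scale $r$ is the measure $\mu_r$ on $\LL$ given by
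$$\mu_r(\phi)=r^{d-n}\int_{\R^n}\int_{O(n)}\phi(\delta_{z,r}\circ\omega)\,d\omega\,dz,$$
where $d\omega$ is the Haar probability measure. We say that $\Omega$ satisfies a \emph{Hardy inequality} if, for some $H<\infty$,
\begin{equation}\int u^2/\delta^2\le H\int|\nabla u|^2,\qquad u\in C_c^\infty(\{\delta>0\}).\label{Hardy}\end{equation}

\begin{Theorem}\label{T-crit}
Let $n\ge2$ and $d\in(n-1,n)$. Let $\Omega\subset\R^n$ be a bounded open set that satisfies a Hardy inequality. Suppose that $\mu_r$ converges vaguely to a Radon measure $\Theta$ as $r\downarrow0$. Then
$$N_\Omega(\lambda)=w_n|\Omega|\lambda^{n/2}-c(\Theta)\lambda^{d/2}+o(\lambda^{d/2}),$$
where $c(\Theta)$ depends only on $\Theta$, and $c(m\Theta)=mc(\Theta)$ for $m>0$.
\end{Theorem}

The existence of $\Cont(\pa\Omega)$ is the convergence of the single number $\mu_r\{f:|f(0)|\le1\}$. The theorem asks for all local statistics to converge. Similar distributions appear in fractal geometry (cf.\ \cite{Ho}), usually with an average over scales, which we do not take.

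For the self-similar application, let $S_1,\dots,S_m$ be contracting similarities of $\R^n$, $n\ge2$, with ratios $q_i$ and attractor $\Gamma$. Assume that $\sum q_i^d=1$ with $d\in(n-1,n)$. Assume also the strong open set condition: there is a bounded open set $G$ meeting $\Gamma$ such that the $S_iG$ are disjoint subsets of $G$. Let $V\subset G$ be open, with
$$\pa V\cap G=\Gamma\cap G,\qquad V\cap S_iG=S_iV\quad\text{for all }i.$$
A bounded open set $\Omega$ is a \emph{self-similar drum} if there are finitely many similarities $T_k$ such that the $T_kG$ are disjoint, $\pa\Omega=\bigcup T_k\Gamma$, and $\Omega\cap T_kG=T_kV$. It is \emph{lattice} if the $\log q_i$ generate a discrete group $\tau\mathbb Z$, $\tau>0$, and \emph{nonlattice} otherwise.

\begin{Theorem}\label{T-ss}
Let $\Omega$ be a self-similar drum.
\begin{enumerate}
\item[(i)] In the nonlattice case, $E_\Omega(\lambda)\sim-c\lambda^{d/2}$ for some $c\in(0,\infty)$.
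\item[(ii)] In the lattice case, $\lim_{k\to\infty}(e^{2k\tau}s)^{-d/2}E_\Omega(e^{2k\tau}s)$ exists for Lebesgue almost every $s>0$.
\end{enumerate}
\end{Theorem}

For example, build a snowflake by erecting equilateral triangles on the middle fraction $p\in(0,\frac13]$ of each side. Take $G$ to be the interior of the convex hull of one of its three arcs, and $V$ the part of $G$ under that arc. Part (i) applies for all but countably many $p$. The classical von Koch snowflake, $p=\frac13$, falls under (ii).

\subsection{Some proofs}
The spectral argument cuts $\Omega$ into cubes whose side is a large fixed number of wavelengths, and imposes Dirichlet or Neumann conditions on the cuts. We cannot bound the difference of the two counts usefully at a given energy. But this difference is nonnegative, and its Laplace transform is small whatever the shape of $\pa\Omega$. So the two bounds meet at almost every energy. An argument of this type shows that the density of states of a random Schr\"odinger operator does not depend on boundary conditions (cf.\ \cite{KM}). When the local statistics converge along all scales, one good energy is enough.

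The two lemmas below are the main steps. We first deduce Theorems \ref{T-crit}, \ref{T-SLE} and \ref{T-loop} from them.

\begin{Lemma}\label{L-ae}
Let $d\in(n-1,n)$. Suppose that a bounded open set $\Omega$ satisfies a Hardy inequality, that
\begin{equation}|\{|\delta|\le r\}|\le Cr^{n-d},\qquad 0<r\le1,\label{upper}\end{equation}
and that $\mu_{r_k}\to\Theta$ vaguely along a sequence $r_k\to0$. Then
$$r_k^d\,E_\Omega(s/r_k^2)\to\xi_\Theta(s),\qquad s\in\Sigma_\Theta,$$
where $\Sigma_\Theta\subset(0,\infty)$ has full Lebesgue measure. The set $\Sigma_\Theta$ and the real function $\xi_\Theta$ depend only on $\Theta$. For $m>0$ we have $\Sigma_{m\Theta}=\Sigma_\Theta$ and $\xi_{m\Theta}=m\xi_\Theta$.
\end{Lemma}

Call $\phi:\LL\to\R$ \emph{isotropic} if $\phi(f\circ\omega)=\phi(f)$ for all $\omega\in O(n)$. Let $\M$ be the Minkowski content measure of $\gamma$; see Section \ref{S-content}.

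\begin{Lemma}\label{L-stat}
There is a deterministic $O(2)$-invariant Radon measure $\Theta_\kappa$ on $\LL$ such that the following holds. Let $\gamma$ be a chordal SLE$_\kappa$ curve in a simply connected domain $D\subset\widehat\C$, and let $\Omega=D\sem\gamma$. Almost surely, for all $\chi\in C_c(D\cap\C)$ and all isotropic $\phi\in C_c(\LL)$,
\begin{equation}I_r(\chi,\phi):=r^{d-2}\int\chi(z)\phi(\delta_{z,r})\,dz\longrightarrow\Theta_\kappa(\phi)\int\chi\,d\M,\qquad r\downarrow0.\label{stat}\end{equation}
If $\kappa\le4$, the same holds when $\Omega$ is the left or the right component of $D\sem\gamma$, with another measure $\Theta'_\kappa$ that is the same for both sides.
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{T-crit}]
Vague convergence implies (\ref{upper}). Fix one $s\in\Sigma_\Theta$. Given any $\lambda_k\to\infty$, apply Lemma \ref{L-ae} with $r_k=\sqrt{s/\lambda_k}$. We get $\lambda_k^{-d/2}E_\Omega(\lambda_k)\to s^{-d/2}\xi_\Theta(s)=:-c(\Theta)$.
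\end{proof}

\begin{proof}[Proof of Theorem \ref{T-SLE}]
We use the facts collected in Section \ref{S-prelim}. The left side of (\ref{main}) is monotone in $t$, and the content is continuous in $t$. So it suffices to treat a fixed $t\in(0,\infty]$. Let $\Omega=D\sem\gamma([0,t])$ and $D'=D\sem\gamma([t,\infty])$.

Let $\phi$ be an isotropic test function, and let $\chi\in C_c(D')$ with $0\le\chi\le1$. By (P1), for small $r$ the quantity $I_r(\chi,\phi)$ is the same for $\Omega$ and for $D\sem\gamma$. Hence it tends to $\Theta_\kappa(\phi)\int\chi\,d\M$. The rest of $\mu_r(\phi)$ comes from points within $O(r)$ of $\pa D\cup\gamma([0,t])$. The points near $\pa D$ contribute $O(r^{d-1})$. So, by Section \ref{S-content},
$$\limsup_{r\downarrow0}|\mu_r(\phi)-I_r(\chi,\phi)|\le C_\phi\int_{\gamma([0,t])}(1-\chi)\,d\M.$$
Let $\chi$ increase to $\one_{D'}$. Since $\M(\gamma([0,t])\sem D')=0$, we obtain $\mu_r\to\Cont(\gamma([0,t]))\Theta_\kappa$. All components of $\Omega$ are simply connected, so (\ref{Hardy}) holds. Theorem \ref{T-crit} now gives (\ref{main}) with $c_\kappa=c(\Theta_\kappa)$.

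For $\kappa\le4$, the same argument shows that each side of $\gamma$ has the coefficient $c(\Theta_\kappa')\Cont(\gamma)$. The two counting functions add up to $N_{D\sem\gamma}$, so $c(\Theta'_\kappa)=c_\kappa/2$.

It remains to show that $c_\kappa>0$. Take $\Omega=D\sem\gamma$, whose complement is connected and unbounded. A Brownian loop of duration $u$ rooted at $x$ disconnects $\overline B(x,\sqrt u)$ from $\infty$ with a fixed positive probability. If $\dist(x,\gamma)\le\sqrt u$, it then leaves $\Omega$. These $x\in\Omega$ have area $(\Cont(\gamma)+o(1))u^{1-d/2}$. So the right side of (\ref{heat}) is at least a positive multiple of $u^{-d/2}$, and $c_\kappa>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-loop}]
We use two properties from \cite[Section 4]{loop}. First, under the loop measure rooted at $z$, given the loop up to its first exit from $B(z,\eps)$, the rest is a chordal SLE$_\kappa$ curve in the complement of that arc. Second, sampling an unrooted loop and then a point from its content measure is the same as sampling a point from the Lebesgue measure and then a loop rooted there.

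By the first property and Lemma \ref{L-stat}, for almost every loop rooted at $z$, the interior satisfies (\ref{stat}) with $\Theta'_\kappa$ for all $\chi\in C_c(\C\sem\{z\})$. By the second, almost every unrooted loop has this property for two distinct points $z$. A partition of unity gives $\mu_r\to\Cont(\gamma)\Theta'_\kappa$, and Theorem \ref{T-crit} applies.
\end{proof}

Section \ref{S-prelim} contains the background. Lemma \ref{L-ae} is proved in Section \ref{S-bracket}, Lemma \ref{L-stat} in Section \ref{S-stat}, and Theorem \ref{T-ss} in Section \ref{S-ss}.

\section{Preliminary}\label{S-prelim}
\subsection{Test functions}
A \emph{test function} of range $R\ge1$ is a function $\phi$ on $\LL$ that vanishes when $|f(0)|\ge R$ and satisfies $|\phi(f)-\phi(g)|\le C\sup_{|x|\le R}|f(x)-g(x)|$. By the Stone--Weierstrass theorem, every element of $C_c(\LL)$ is a uniform limit of test functions supported in a common compact set, and a countable family of test functions suffices for this. The average of a test function over $O(n)$ is again a test function. So the convergence of $\mu_r$ can be checked on isotropic test functions.

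For $a>0$ put $Z_af=a^{-1}f(a\,\cdot)$, so that $\delta_{z,ar}=Z_a\delta_{z,r}$. We record two elementary facts.

\begin{enumerate}
\item[(P1)] If $\phi$ has range $R$, then $\phi(\delta_{z,r})$ vanishes unless $\pa\Omega$ meets $B(z,Rr)$, and it depends only on $\Omega\cap B(z,3Rr)$.
\item[(P2)] Let $F$ be a homeomorphism of $B=B(0,10R)$ onto an open set that moves no point by more than $\eta\le\frac1{10}$. Suppose $\Omega'\cap F(B)=F(\Omega\cap B)$. If $|\delta^\Omega(0)|\le R$ or $|\delta^{\Omega'}(0)|\le R$, then $|\delta^\Omega-\delta^{\Omega'}|\le3\eta$ on $\overline B(0,R)$.
\end{enumerate}
In (P2), the absolute values differ by at most $\eta$ because $F$ matches the two boundaries. If $x$ lies in exactly one of $\Omega,\Omega'$, then $\pa\Omega'$ meets the segment $[x,F(x)]$. This gives the bound.

\subsection{Hardy inequality and heat trace}
We use two results of Ancona (\cite{An}). First, (\ref{Hardy}) holds with $H=16$ in every simply connected proper subdomain of $\C$. Second, it holds in a bounded open set $\Omega\subset\R^n$ whose complement has uniform capacity density. This means that, for $x\in\pa\Omega$ and $\rho\le\diam\Omega$, Brownian motion started in $B(x,\rho)$ hits $\Omega^c$ before leaving $B(x,2\rho)$ with probability bounded below.

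Our Brownian motions in $\R^n$ have generator $\Delta$. Writing the heat trace as an integral over loops gives
\begin{equation}-\int_0^\infty ue^{-u\lambda}E_\Omega(\lambda)\,d\lambda=(4\pi u)^{-n/2}\int_\Omega\PP^u_{x,x}[\text{the loop leaves }\Omega]\,dx,\label{heat}\end{equation}
where $\PP^u_{x,x}$ is the law of the Brownian bridge from $x$ to $x$ of duration $u$. If $\lambda^{-d/2}E_\Omega(\lambda)\to-c$, the left side is $(c+o(1))u^{-d/2}\int_0^\infty y^{d/2}e^{-y}dy$ as $u\downarrow0$.

\subsection{Estimates for chordal SLE}
We refer to \cite{Law} for the basic theory. For SLE in $\HH$ from $0$ to $\infty$, we write $K_t$ for the hulls, $g_t$ for the Loewner maps, $W_t$ for the driving function and $\F_t$ for the filtration.

In any simply connected domain $D\subsetneq\C$,
\begin{equation}\PP[\dist(z,\gamma)\le r]\le C\big(r/\dist(z,\pa D)\big)^{2-d}.\label{one}\end{equation}
For $z,w$ in a compact set $U\subset\HH$,
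\begin{equation}\PP[\dist(z,\gamma)\le r,\ \dist(w,\gamma)\le r]\le C_U\,r^{4-2d}|z-w|^{d-2}.\label{two}\end{equation}
See \cite{Bf,LW}. The curve in $\HH$ tends to $\infty$ (\cite{RS}). It is almost surely locally H\"older continuous on $(0,\infty)$, with a deterministic exponent $2\nu\in(0,1)$ (\cite{JL}).

For $z\in D$ and SLE in $D$ from $a$ to $b$, there are a unique $x\in(0,2\pi)$ and a conformal map $F$ from $(\D;0,e^{ix},1)$ onto $(D;z,a,b)$. We call $x$ the \emph{angle} and $\Upsilon=|F'(0)|$ the \emph{conformal radius} at $z$. Recall that $\Upsilon/4\le\dist(z,\pa D)\le\Upsilon$.

Consider SLE in $\D$ from $e^{ix}$ to $1$. Let $T_s$ be the time at which the conformal radius at $0$ of the remaining domain equals $e^{-s}$, and let $X_s$ be the angle at that time. Put $\alpha=\frac8\kappa-1$. Weighting by the martingale $\one_{\{T_s<\infty\}}e^{(2-d)s}\sin^\alpha(X_s/2)$ gives two-sided radial SLE (cf.\ \cite{LW,LR}), under which
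$$dX_s=\sqrt\kappa\,dB_s+2\cot(X_s/2)\,ds.$$
The expansion in \cite[proof of Proposition 4.2]{Holder} shows that the transition density of this diffusion is $c\sin^{8/\kappa}(y/2)(1+O(e^{-s}))$, uniformly for $s\ge1$. Undoing the weighting, we get, for bounded $v$ and $s\ge1$,
\begin{equation}e^{(2-d)s}\,\EE[v(X_s);T_s<\infty]=\ell(v)\sin^\alpha(x/2)+O(e^{-s}\|v\|_\infty),\label{mix}\end{equation}
where $\ell(v)=c\int_0^{2\pi}v(y)\sin(y/2)\,dy$.

\begin{Proposition}\label{P-trans}
There are $C,\beta>0$ such that SLE in $\HH$ satisfies $\PP[\gamma([1,\infty))\cap B(0,\eps)\ne\emptyset]\le C\eps^\beta$.
\end{Proposition}
\begin{proof}
Let $\tau_\rho$ be the hitting time of $\{|z|=\rho\}$. Since $\tau_1\le1$, it suffices to bound the probability of a visit to $B(0,\eps)$ after $\tau_1$. For $\kappa\le4$, a power bound for this probability is the chordal escape estimate of Field and Lawler (\cite{FL}).

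For $\kappa\in(4,8)$, almost surely $\dist(0,\HH\sem K_t)\to\infty$ (\cite{RS}, \cite[Chapter 6]{Law}). Choose $\Lambda$ so that, with probability at least $\frac12$, the curve swallows $\HH\cap B(0,8)$ before leaving $B(0,\Lambda-8)$. The map $g_{\tau_\rho}-W_{\tau_\rho}$ moves points by at most $7\rho$. So, given $\F_{\tau_\rho}$, the set $\HH\cap B(0,\rho)$ is swallowed by time $\tau_{\Lambda\rho}$ with probability at least $\frac12$. After that the curve cannot enter $B(0,\rho)$. Apply this for $\rho=\eps,\Lambda\eps,\Lambda^2\eps,\dots$, as long as $\Lambda\rho\le1$.
\end{proof}

\subsection{Minkowski content measure}\label{S-content}
The following is due to Lawler and Rezaei (\cite{LR}); see also \cite[Section 2.2]{Holder}. For SLE in $\HH$, almost surely $\Cont(\gamma([0,t]))$ exists and is continuous and strictly increasing in $t$. The measures $r^{d-2}\one_{\{\dist(z,\gamma)\le r\}}dz$ converge vaguely on $\C$ to a measure $\M$ carried by $\gamma\cap\HH$, and
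$$\M(\gamma([0,t]))=\Cont(\gamma([0,t])),\qquad\M\big(\gamma([0,t])\cap\gamma([t,\infty))\big)=0.$$
Under a conformal map $F$, the content measure becomes $F_*(|F'|^d\M)$ (\cite[Lemma 2.6]{loop}). This defines $\M$ inside any simply connected domain.

Suppose that $D$ is bounded by an analytic Jordan curve and $\gamma$ runs from $a$ to $b$. The map from $\HH$ extends conformally across $\R$, so the measures above converge vaguely on $\C\sem\{b\}$. By reversibility (\cite{rev,MS}), they also converge on $\C\sem\{a\}$. Hence they converge weakly on $\C$ to a finite measure $\M$ with $\M(\pa D)=0$.

\section{Bracketing at Almost Every Energy}\label{S-bracket}
In this section we prove Lemma \ref{L-ae}. Let $\LL_H$ be the set of $f\in\LL$ for which (\ref{Hardy}) holds with $f$ in place of $\delta$. It is closed, because a compact subset of $\{f>0\}$ lies in $\{g>0\}$ for all $g$ near $f$. It is also invariant under translations, $O(n)$ and the maps $Z_a$. So $\mu_r$ and $\Theta$ are carried by $\LL_H$.

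\subsection{A single cube}
Let $L\ge4$ and $Q=(-\frac L2,\frac L2)^n$, and let $Q'$ be the concentric closed cube of side $L-2$. For a compact set $A\subset\overline Q$, let $H^1(Q;A)$ be the closure in $H^1(Q)$ of the smooth functions on $\overline Q$ that vanish near $A$. The form $\int|\nabla u|^2$ on this space has Dirichlet conditions on $A$ and Neumann conditions on the rest of $\pa Q$. Let $n(A,s)$ be the number of its eigenvalues in $[0,s]$. For $f\in\LL$ define
$$n^-(f,s)=N_{Q\cap\{f>0\}}(s),\quad n^+(f,s)=n(\overline Q\cap\{f\le0\},s),\quad n^*(f,s)=n(Q'\cap\{f\le0\},s).$$
By the min-max principle, $n^-\le n^+\le n^*\le n(\emptyset,s)<\infty$.

\begin{Lemma}\label{L-cube}
These three functions are Borel measurable, and the following hold.
\begin{enumerate}
\item[(i)] If $f_j\to f$ in $\LL$, then $\liminf n^-(f_j,s)\ge n^-(f,s)$.
\item[(ii)] If $f_j\to f$ in $\LL_H$, then $\limsup n^+(f_j,s)\le n^*(f,s)$.
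\item[(iii)] For every $f\in\LL$, $\int_0^\infty(n^*(f,s)-n^-(f,s))e^{-s}ds\le C_nL^{n-1}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
In each of the three problems, a finite-dimensional space of smooth trial functions vanishing near the obstacle remains admissible when $f$ is slightly perturbed. So each eigenvalue is upper semicontinuous in $f$. This gives the measurability and (i).

(ii) Suppose $n^+(f_j,s)\ge m$ along a subsequence, and take the first $m$ orthonormal eigenfunctions. Along a further subsequence they converge weakly in $H^1(Q)$ and strongly in $L^2(Q)$. The limits are orthonormal, and the Rayleigh quotient is at most $s$ on their span. It remains to show that each limit $u=\lim u_j$ lies in $H^1(Q;Q'\cap\{f\le0\})$.

Fix $\chi\in C_c^\infty(Q)$ equal to $1$ near $Q'$. Then $(1-\chi)u$ lies in the required space, so we consider $v=\chi u$. Since $\chi u_j\in H^1_0(\{f_j>0\})$, the Hardy inequality gives
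$$\int\frac{(\chi u_j)^2}{(\max(f_j,0)+\eps)^2}\le C$$
uniformly in $j$ and $\eps>0$. Let $j\to\infty$ and then $\eps\downarrow0$. We find that $v=0$ a.e.\ on $\{f\le0\}$ and that $\int_{\{f>0\}}v^2/f^2<\infty$.

Put $\zeta_\eps=\min(1,\max(f/\eps-1,0))$. The function $\zeta_\eps v$ has compact support in $Q\cap\{f>0\}$, and
$$\int v^2|\nabla\zeta_\eps|^2\le4\int_{\{0<f\le2\eps\}}v^2/f^2\to0.$$
Also $\nabla v=0$ a.e.\ on $\{v=0\}$. Hence $\zeta_\eps v\to v$ in $H^1$, and $v\in H_0^1(Q\cap\{f>0\})$, as needed.

(iii) The integral is the difference of two heat traces at time $1$. The semigroup of the form on $H^1(Q;A)$ is that of reflected Brownian motion in $\overline Q$ killed on hitting $A$ (\cite[Section 4.4]{FOT}). Its trace is the mass of the reflected Brownian loops of duration $1$ that avoid $A$, the root being integrated over $Q$. So the difference is the mass of the loops that avoid $Q'\cap\{f\le0\}$ but hit $\pa Q\cup\{f\le0\}$.

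Such a loop cannot stay in the interior of $Q'$. The difference is therefore at most the Neumann heat trace of $Q$ minus the Dirichlet heat trace of $Q'$, which equals
$$\Big(\sum_{k\ge0}e^{-\pi^2k^2/L^2}\Big)^n-\Big(\sum_{k\ge1}e^{-\pi^2k^2/(L-2)^2}\Big)^n.$$
Both sums are $L/\sqrt{4\pi}+O(1)$, and (iii) follows.
\end{proof}

\subsection{Summing over cubes}
\begin{proof}[Proof of Lemma \ref{L-ae}]
For $\bullet\in\{-,+,*\}$ define
$$\psi^\bullet_{L,s}(f)=L^{-n}\one_{\{|f(0)|\le\sqrt nL\}}\Big(n^\bullet(f,s)-w_ns^{n/2}|Q\cap\{f>0\}|\Big).$$
These functions are bounded and have compact support in $\LL$. We first show that
\begin{equation}\mu_r(\psi^-_{L,s})-C_sL^{n-1-d}\le r^dE_\Omega(s/r^2)\le\mu_r(\psi^+_{L,s})+C_sL^{n-1-d},\label{bracket}\end{equation}
where $C_s$ does not depend on $r$ or $L$.

Let $\Omega_r=r^{-1}\Omega$, so that $E_\Omega(s/r^2)=E_{\Omega_r}(s)$. Take a grid of cubes of side $L$, in any position and orientation. Call a cube \emph{near} if its center is within $\sqrt nL$ of $\pa\Omega_r$. Every other closed cube is either disjoint from $\overline{\Omega_r}$ or contained in $\Omega_r$. Call the latter cubes \emph{inner}. Group the inner cubes into maximal dyadic blocks, each of which is a cube of side $2^jL$ for some $j\ge0$.

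The parent of a maximal block contains a cube that is not inner. So a block of side $L'$ lies within $CL'$ of $\pa\Omega_r$, and by (\ref{upper}) there are at most $C(L'r)^{-d}$ such blocks. For each of them, the Dirichlet and Neumann counts at energy $s$ are $w_ns^{n/2}L'^n+O_s(L'^{n-1})$. Since $d>n-1$, these errors add up to at most
$$C_s\sum_{j\ge0}(2^jLr)^{-d}(2^jL)^{n-1}\le C_sr^{-d}L^{n-1-d}.$$

Dirichlet conditions on the faces of the blocks and near cubes give a lower bound for $N_{\Omega_r}(s)$, in which each near cube contributes its $n^-$. Neumann conditions give an upper bound, in which it contributes its $n^+$. Subtract the volume term, and average over the position and orientation of the grid. The sums over near cubes become $r^{-d}\mu_r(\psi^\pm_{L,s})$. This proves (\ref{bracket}).

Next we let $r=r_k\to0$. By (\ref{upper}), for every $x\in\R^n$ and $a>0$,
\begin{equation}\Theta\{|f(x)|<a\}\le\liminf_k\mu_{r_k}\{|f(x)|<a\}\le Ca^{n-d}.\label{mass}\end{equation}
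By Fubini's theorem, $|\{f=0\}|=0$ for $\Theta$-a.e.\ $f$. At such $f$ the volume $|Q\cap\{f>0\}|$ is continuous. For $j\ge2$ choose $L_j\in[2^j,2^{j+1}]$ with $\Theta\{|f(0)|=\sqrt nL_j\}=0$, making the same choice for all positive multiples of $\Theta$.

Let $L=L_j$. By Lemma \ref{L-cube} (i), $\psi^-_{L,s}$ is lower semicontinuous at $\Theta$-a.e.\ point. By Lemma \ref{L-cube} (ii), the upper semicontinuous envelope of $\psi^+_{L,s}$ on $\LL_H$ is at most $\psi^*_{L,s}$ at $\Theta$-a.e.\ point. So (\ref{bracket}) and the portmanteau theorem show that all limit points of $r_k^dE_\Omega(s/r_k^2)$ lie in
\begin{equation}\Big[\Theta(\psi^-_{L_j,s})-C_sL_j^{n-1-d},\ \Theta(\psi^*_{L_j,s})+C_sL_j^{n-1-d}\Big].\label{interval}\end{equation}

The gap $\Theta(\psi^*_{L_j,s}-\psi^-_{L_j,s})$ is nonnegative. By Lemma \ref{L-cube} (iii) and (\ref{mass}),
$$\int_0^\infty\Theta(\psi^*_{L_j,s}-\psi^-_{L_j,s})e^{-s}ds\le CL_j^{-n}L_j^{n-d}L_j^{n-1}=CL_j^{n-1-d}.$$
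This is summable in $j$. So the set $\Sigma_\Theta$ of those $s$ for which the gap tends to $0$ has full measure. For $s\in\Sigma_\Theta$ the lengths of the intervals (\ref{interval}) tend to $0$. Hence $r_k^dE_\Omega(s/r_k^2)$ converges to $\xi_\Theta(s):=\lim_j\Theta(\psi^-_{L_j,s})$. The statements about $m\Theta$ follow from these definitions.
\end{proof}

\section{Local Statistics of SLE}\label{S-stat}
We now prove Lemma \ref{L-stat}. For functions of $|f(0)|$ alone, it is the theorem of Lawler and Rezaei. As in \cite{LR}, we show that a combination of local observables with asymptotic mean zero has a small integral. We obtain the cancellation from martingale differences in capacity time.

Throughout, $\Omega$ is either $D\sem\gamma$ or, for $\kappa\le4$, its left component. The right component is handled by reflection, and gives the same measure because our functions are isotropic. We fix an isotropic test function $\phi$ of range $R$. Constants may depend on $\phi$.

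\subsection{One-point estimates}
\begin{Lemma}\label{L-one}
There are $\theta(\phi)\in\R$ and $\eps_0>0$ such that the following holds for SLE in any simply connected domain $D\subsetneq\C$. If $z\in D$ has angle $x$ and conformal radius $\Upsilon$, and $\eps=r/\Upsilon\le\eps_0$, then
$$\EE[\phi(\delta_{z,r})]=\eps^{2-d}\big(\theta(\phi)\sin^\alpha(x/2)+O(\eps^{1/2})\big),$$
uniformly in $D$ and $z$. The functional $\theta$ is linear and positive, and $\theta(\phi\circ Z_a)=a^{2-d}\theta(\phi)$.
\end{Lemma}
\begin{proof}
Let $u(x,\eps)=\EE[\phi(\delta_{0,\eps})]$ for SLE in $\D$ from $e^{ix}$ to $1$. Realize the curve in $D$ as the image of this curve under the map $F$ with $F(0)=z$. By the Koebe distortion theorem, $w\mapsto(F(\eps w)-z)/r$ is within $O(\eps)$ of a rotation on $B(0,10R)$. By (P2) and isotropy, the values of $\phi$ for the two curves differ by $O(\eps)$. Both vanish unless the curve in $\D$ comes within $2R\eps$ of $0$. So (\ref{one}) gives, for small $\eps$,
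\begin{equation}\EE[\phi(\delta_{z,r})]=u(x,\eps)+O(\eps^{3-d}).\label{compare}\end{equation}

Put $v_t(x)=e^{(2-d)t}u(x,e^{-t})$ for $t\ge t_0$, where $t_0\ge1$ is large. By (\ref{one}), these functions are uniformly bounded. For SLE in $\D$, the variable $\phi(\delta_{0,e^{-s-t}})$ vanishes on $\{T_s=\infty\}$. On $\{T_s<\infty\}$, it can be computed from the curve after $T_s$ in the remaining domain, by (P1). Apply (\ref{compare}) in that domain, and use $\PP[T_s<\infty]\le Ce^{-(2-d)s}$ and (\ref{mix}). For $s,t\ge t_0$ we get
$$v_{s+t}(x)=e^{(2-d)s}\EE[v_t(X_s);T_s<\infty]+O(e^{-t})=\ell(v_t)\sin^\alpha(x/2)+O(e^{-s}+e^{-t}).$$
Taking $x=\pi$ and exchanging $s$ and $t$ shows that $\ell(v_t)-\ell(v_s)=O(e^{-s}+e^{-t})$. So $\ell(v_t)=\theta(\phi)+O(e^{-t})$ for some number $\theta(\phi)$. Taking $s=t$ gives $v_{2t}(x)=\theta(\phi)\sin^\alpha(x/2)+O(e^{-t})$. Together with (\ref{compare}), this is the estimate.

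The last assertions follow from $\theta(\phi)=\lim_{\eps\downarrow0}\eps^{d-2}u(\pi,\eps)$ and $\delta_{0,a\eps}=Z_a\delta_{0,\eps}$.
\end{proof}

Until the last step of this section, $D=\HH$ and $U\subset\HH$ is compact. For $z\in U$ and small $\rho>0$, let $\sigma_z$ be the hitting time of $\overline B(z,\rho)$.

\begin{Lemma}\label{L-return}
For $z\in U$ and $h>0$,
$$\PP\big[\sigma_z<\infty,\ \gamma([\sigma_z+h,\infty))\cap B(z,\rho)\ne\emptyset\big]\le C_U\,\rho^{2-d}(\rho/h)^{\beta/2}.$$
\end{Lemma}
\begin{proof}
Write $\sigma=\sigma_z$ and condition on $\F_\sigma$, on the event $\{\sigma<\infty\}$. The set $\R\cup\gamma([0,\sigma])$ joins $\pa B(z,\rho)$ to $\infty$. As $y\to\infty$, Brownian motion from $iy$ reaches $B(z,\frac12\operatorname{Im}z)$ before $\R$ with probability $O(1/y)$. By the Beurling estimate, it then reaches $B(z,\rho)$ before $\R\cup\gamma([0,\sigma])$ with probability $O(\sqrt\rho)$.

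The set $J=g_\sigma(B(z,\rho))-W_\sigma$ is connected and has $0$ in its closure. For such a set, the probability that Brownian motion from $iy$ hits it before $\R$ is at least $c\diam(J)/y$ for large $y$. By conformal invariance, $J\subset B(0,C_U\sqrt\rho)$.

By the domain Markov property, scaling and Proposition \ref{P-trans}, the conditional probability of a visit to $B(z,\rho)$ after $\sigma+h$ is at most $C_U(\rho/h)^{\beta/2}$. Now use (\ref{one}).
\end{proof}

\subsection{Almost sure convergence}
\begin{Lemma}\label{L-zero}
If $\theta(\phi)=0$ and $\chi\in C_c(\HH)$, then almost surely $I_{2^{-k}}(\chi,\phi)\to0$.
\end{Lemma}
\begin{proof}
Let $U$ be the support of $\chi$. For small $r$, define $\rho$, $h$ and $t_j$ by
$$r=\rho^{1+\beta/8},\qquad h=\sqrt\rho,\qquad t_j=jh.$$
Let $Y_z=r^{d-2}\chi(z)\phi(\delta_{z,r})$. We may assume that $3Rr<\rho$, so $Y_z=0$ when $\sigma_z=\infty$. For $j\ge0$, define the disjoint random sets
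$$A_j=\{z\in U:\ t_j\le\sigma_z<t_{j+1},\ |z-\gamma(t_j)|\le h^\nu\}.$$
Almost surely, the visits of $\gamma$ to a compact neighborhood of $U$ in $\HH$ occur in a compact subset of $(0,\infty)$, near which $\gamma$ is $2\nu$-H\"older continuous. So almost surely, for all small $r$, every $z\in U$ with $\sigma_z<\infty$ lies in some $A_j$. Then
$$I_r(\chi,\phi)=\sum_jV_j,\qquad V_j:=\int_{A_j}Y_z\,dz.$$
By the Borel--Cantelli lemma, it suffices to bound $\EE|\sum V_j|$ by a positive power of $r$. We do this in three steps.

\emph{Conditional means.} At time $\sigma_z$ the conformal radius at $z$ lies in $[\rho,4\rho]$. By Lemma \ref{L-one} and $\theta(\phi)=0$,
$$|\EE[Y_z|\F_{\sigma_z}]|\le C\rho^{d-2}(r/\rho)^{1/2}\qquad\text{on }\{\sigma_z<\infty\}.$$
The intersection of $\{z\in A_j\}$ with any event of $\F_{t_j}$ belongs to $\F_{\sigma_z}$. So, by (\ref{one}),
\begin{equation}\sum_j\EE\big|\EE[V_j|\F_{t_j}]\big|\le\int_U\EE\big[|\EE[Y_z|\F_{\sigma_z}]|;\sigma_z<\infty\big]dz\le C\rho^{\beta/16}.\label{e1}\end{equation}

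\emph{Removing the distant future.} If the curve does not visit $B(z,\rho)$ after a time $t$, then $Y_z$ is determined by $\gamma|_{[0,t]}$. For $\Omega=\HH\sem\gamma$ this is (P1). For the left component, we may suppose that the curve meets $B(z,\rho)$. Each point of $B(z,\rho)\sem\gamma$ can then be joined to $\gamma([0,t])$ by a segment in the ball. The point lies in $\Omega$ exactly when this segment first meets $\gamma([0,t])$ from the left.

For $z\in A_j$, let $\widehat Y_z$ be the common value of $Y_z$ over all continuations of $\gamma|_{[0,t_{j+2}]}$ that avoid $B(z,\rho)$, or $0$ if there are none. Then $\widehat V_j:=\int_{A_j}\widehat Y_z\,dz$ is $\F_{t_{j+2}}$-measurable, and
\begin{equation}|\widehat Y_z|\le Cr^{d-2}\one_{\{\dist(z,\gamma)\le Rr\}}.\label{dom}\end{equation}
Since $t_{j+2}\ge\sigma_z+h$ on $\{z\in A_j\}$, we have $\widehat Y_z=Y_z$ outside the event in Lemma \ref{L-return}. As $2-d<1$, this gives
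\begin{equation}\sum_j\EE|V_j-\widehat V_j|\le C(\rho/r)^{2-d}\rho^{\beta/4}\le C\rho^{\beta/8}.\label{e2}\end{equation}

\emph{Orthogonality.} Let $M_j=\widehat V_j-\EE[\widehat V_j|\F_{t_j}]$. The $M_j$ with even $j$ are martingale differences, and so are those with odd $j$. The sets $A_j$ are disjoint and have diameter at most $2h^\nu$. By (\ref{dom}) and (\ref{two}),
\begin{equation}\EE\Big[\Big(\sum_jM_j\Big)^2\Big]\le2\sum_j\EE[\widehat V_j^2]\le C\iint_{z,w\in U,\ |z-w|\le2h^\nu}|z-w|^{d-2}\,dz\,dw\le Ch^{\nu d}.\label{e3}\end{equation}

Combining (\ref{e1}), (\ref{e2}) and (\ref{e3}), we get $\EE|\sum V_j|\le C(\rho^{\beta/16}+\rho^{\nu d/4})$, as desired.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L-stat}]
Let $\phi_0(f)=\max(1-|f(0)|,0)=\int_0^1\one_{\{|f(0)|\le a\}}da$. By Section \ref{S-content},
$$I_r(\chi,\phi_0)\to\frac1{3-d}\int\chi\,d\M.$$
Since $\M\ne0$, Lemma \ref{L-zero} forces $\theta(\phi_0)>0$. The positive functional $\theta/((3-d)\theta(\phi_0))$ extends to an $O(2)$-invariant Radon measure $\Theta$ on $\LL$, which satisfies
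\begin{equation}\Theta(\phi\circ Z_a)=a^{2-d}\Theta(\phi).\label{scale}\end{equation}
This is $\Theta_\kappa$ or $\Theta'_\kappa$, according to the choice of $\Omega$.

Apply Lemma \ref{L-zero} to $\phi-\theta(\phi)\phi_0/\theta(\phi_0)$. It gives (\ref{stat}) along $r=2^{-k}$, almost surely for each $\chi$ and $\phi$. Use countable dense families and linear combinations of the products $\chi\phi$. We find that almost surely, for every $\Phi\in C_c(\HH\times\LL)$ that is isotropic in the second variable,
\begin{equation}r^{d-2}\int\Phi(z,\delta_{z,r})\,dz\to\int\Phi\,d(\M\otimes\Theta)\label{marked}\end{equation}
along $r=2^{-k}$.

Any sequence of radii tending to $0$ has a subsequence of the form $a_i2^{-k_i}$ with $a_i\to a\in[1,2]$. The functions $a_i^{d-2}\Phi(z,Z_{a_i}f)$ converge uniformly to $a^{d-2}\Phi(z,Z_af)$ and are supported in a common compact set. By (\ref{scale}), the limit has the same integral as $\Phi$. So (\ref{marked}) holds as $r\downarrow0$ without restriction.

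Finally, let $F$ map $\HH$ conformally onto $D$, and let $\chi\in C_c(D\cap\C)$. On balls of radius $O(r)$ centered in the support of $\chi\circ F$, the map $F$ is within $O(r^2)$ of a similarity. Only a set of $z$ of area $O(r^{2-d})$ contributes to the integrals. So by (P2), for an isotropic test function $\phi$, the quantity $I_r(\chi,\phi)$ for $F(\Omega)$ equals
$$r^{d-2}\int|F'(z)|^2\chi(F(z))\,\phi\big(Z_{1/|F'(z)|}\delta^\Omega_{z,r}\big)\,dz+o(1).$$
By (\ref{marked}) and (\ref{scale}), this tends to $\Theta(\phi)\int|F'|^d\,(\chi\circ F)\,d\M$. This is (\ref{stat}) in $D$ for test functions. The general case follows by approximation.
\end{proof}

\section{Self-Similar Drums}\label{S-ss}
The renewal argument below is the usual one for the Minkowski content of a self-similar set (cf.\ \cite{Ga}), applied to general test functions.

\begin{proof}[Proof of Theorem \ref{T-ss}]
For a finite word $w$ in the letters $1,\dots,m$, let $S_w$ be the corresponding composition and $q_w$ its ratio. Let $\mathcal W_r$ be the set of words whose ratio is at most $r$, while that of every proper prefix is greater than $r$. Then $q_w\asymp r$ on $\mathcal W_r$ and $\sum_{w\in\mathcal W_r}q_w^d=1$, so $\#\mathcal W_r\asymp r^{-d}$. The sets $S_w\Gamma$, $w\in\mathcal W_r$, cover $\Gamma$. This gives (\ref{upper}).

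The set $\Gamma$ has Hausdorff dimension $d>n-2$, so it is not polar. Every ball of radius $\rho\le\diam\Omega$ centered on $\pa\Omega$ contains a copy of $\Gamma$ of size comparable to $\rho$ that lies in $\pa\Omega$. So $\Omega^c$ has uniform capacity density, and (\ref{Hardy}) holds.

We claim that for some $\eta>0$ and all $r\le1$,
\begin{equation}|\{z:\dist(z,\Gamma)\le r,\ \dist(z,G^c)\le r\}|\le Cr^{n-d+\eta}.\label{edge}\end{equation}
Since $G$ meets $\Gamma$, there is a word $u$ with $S_u\Gamma\subset G$. If $w$ begins with $vu$, then
$$\dist(S_w\Gamma,G^c)\ge\dist(S_vS_u\Gamma,(S_vG)^c)=q_v\dist(S_u\Gamma,G^c).$$
Hence, for small $r$, if $S_w\Gamma$ comes within $2r$ of $G^c$, then $u$ does not occur among the first $c\log(1/r)$ letters of $w$. For independent letters with probabilities $q_i^d$, this has probability $O(r^\eta)$. So there are $O(r^{-d+\eta})$ such words in $\mathcal W_r$, which proves (\ref{edge}).

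Let $\phi$ be an isotropic test function of range $R$. Define
$$y(t)=r^{d-n}\int_{\{\dist(z,G^c)>3Rr\}}\phi(\delta^V_{z,r})\,dz,\qquad r=e^{-t}.$$
This function vanishes near $-\infty$. It is continuous, because the positive level sets of a distance function are Lebesgue null. By (P1) and $V\cap S_iG=S_iV$, the points with $\overline B(z,3Rr)\subset S_iG$ contribute $q_i^dy(t+\log q_i)$. Any other contributing point is within $3Rr$ of both $S_i\Gamma$ and $(S_iG)^c$ for some $i$. By (\ref{edge}),
$$y(t)=\sum_iq_i^d\,y(t+\log q_i)+g(t),$$
where $g$ is continuous, vanishes near $-\infty$, and is $O(e^{-\eta t})$. In the same way, if $T_k$ has ratio $a_k$, then
$$\mu_r(\phi)=\sum_ka_k^d\,y(\log(a_k/r))+O(r^\eta).$$

The function $g$ is directly Riemann integrable. By the key renewal theorem (\cite[Chapter XI]{Fe}), $y(t)$ converges as $t\to\infty$ in the nonlattice case, and along each coset of $\tau\mathbb Z$ in the lattice case. So $\mu_r$ converges vaguely as $r\downarrow0$ in the first case, and along $r=e^{-k\tau}$ in the second. Lemma \ref{L-ae} gives (ii), and Theorem \ref{T-crit} gives the existence of $c$ in (i).

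To see that $c>0$, consider the sets $T_1S_wV$, $w\in\mathcal W_r$. They are disjoint subsets of $\Omega$ of total volume comparable to $r^{n-d}$. A Brownian loop of duration $r^2$ rooted in $T_1S_wV$ hits the nonpolar set $T_1S_w\Gamma\subset\pa\Omega$ with probability bounded below. So the right side of (\ref{heat}), with $u=r^2$, is at least a positive multiple of $r^{-d}$.
\end{proof}

\begin{Remark}
In the lattice case our result is weaker than the conjecture in \cite{La2}. We obtain almost every phase $s$, not every phase, and we do not show that the limit is a nonconstant function of $s$. The local statistics are known to converge only along geometric sequences, so one good energy no longer reaches every large $\lambda$.
\end{Remark}

\begin{Remark}
We have no closed formula for $c_\kappa$ and no rate of convergence in (\ref{main}). We expect that $\Theta_\kappa$ describes the two-sided whole-plane SLE$_\kappa$ curve of \cite{Holder,loop}, seen from a Lebesgue-typical point of the plane. The proof does not need this identification. We have also not treated Neumann conditions on the curve, for which the number of eigenvalues contributed by one cube has no deterministic bound.
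\end{Remark}

\end{document}
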